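\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{times,amssymb,amsmath,amsthm}
\usepackage[square]{natbib}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bA}{\mathcal{A}}
\newcommand{\bB}{\mathcal{B}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\Test}{\textsc{Test}}
\DeclareMathOperator{\Csp}{CSP}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\acl}{acl}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\title{Classification transfer from finite domains\\ to $\omega$-stable constraint languages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Bodirsky--Pinsker dichotomy conjecture for all $\omega$-stable structures in its scope. That is, the Constraint Satisfaction Problem (CSP) of an $\omega$-stable first-order reduct of a finitely homogeneous structure is NP-complete if the reduct pp-constructs $K_3$, and is in P otherwise. In particular, we classify every constraint language with a first-order interpretation in $(\N;=)$, in any dimension and with no basic relations assumed present. A single algorithm solves the tractable cases, by polynomially many calls to a tractable finite-domain CSP. Its analysis combines an elimination argument of Mar\'oti with the geometry of $\omega$-categorical $\omega$-stable structures.
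\end{abstract}

\section{Introduction}

Many formalisms for qualitative reasoning describe an object by a fixed number of coordinates, and relate objects by comparing those coordinates. The Interval Algebra \citep{Allen} and the Block Algebra \citep{Block} are of this kind. In logical terms, they have a first-order interpretation in $(\Q;<)$. The basic computational task is to decide whether given partial information is consistent, and a long-standing aim, put forward by \citet{Hirsch} among others, is to know the complexity of this task for every fragment of such a formalism.

These tasks are \emph{constraint satisfaction problems} (CSPs). Over a finite domain, every CSP is in P or NP-complete \citep{Bulatov,Zhuk}. The \emph{Bodirsky--Pinsker conjecture} \citep{BPP} predicts the same for first-order reducts of finitely bounded homogeneous structures, which include everything interpretable in $(\Q;<)$. It also predicts the border: the CSP should be in P unless the language pp-constructs the triangle $K_3$ \citep{wonderland}.

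\citet{BJMM} proposed that new classifications be obtained from old ones by transfer along interpretations. Building on the temporal classification of \citet{temporal}, the journal version of that work \citep{BJMMS} classifies the first-order expansions of the basic relations of the Interval and Block Algebras. It names the class of all structures interpretable in $(\Q;<)$ as a milestone for the conjecture, and points out that this class contains the stable finitely homogeneous structures. The method needs the basic relations, since it is through them that the coordinates of an object can be reached by primitive positive (pp) formulas.

Without such relations little was known, even when coordinates are only compared for \emph{equality}. There are dichotomies for equality languages \citep{equality}, for reducts of unary structures \citep{unary} and, more generally, for $\omega$-categorical monadically stable structures \citep{Bodor}. But already the grid $\N^2$, with the relations ``same row'' and ``same column'', fails to be monadically stable. Moreover, the structures interpretable in $(\N;=)$ are not closed under taking model-complete cores \citep{BBM}, which obstructs the usual first step of a classification. From the other side, stable $\omega$-categorical structures in general have no dichotomy, and their CSPs can be undecidable \citep{BBHS}.

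We prove the conjecture, with its predicted border, for every structure that is interpretable in $(\Q;<)$ and has an $\omega$-stable model-complete core (Theorem~\ref{thm:main}). By work of Lachlan, this covers \emph{all $\omega$-stable structures in the scope of the conjecture}. In particular it covers all structures interpretable in $(\N;=)$, and all first-order reducts of stable finitely homogeneous structures (Corollary~\ref{cor:main}). We do not settle the case of an unstable core.

The classification that we transfer is the finite-domain one. We regard an instance, together with the sets of values for its variables and constraints, as a many-sorted structure, and examine the core of \emph{this} structure. If the core is finite, then the finite-domain theorem applies. If it is infinite, then stability theory supplies an absorbing binary polymorphism. With it we pose the search for an impossible endomorphism of the core as a new instance with fewer orbits per variable, which has a solution by induction.

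Several ingredients have earlier sources. The idea of finding an endomorphism of an instance by solving an instance with smaller domains is due to \citet{Maroti}, over finite domains. Absorption was developed by \citet{absorption}. Our Lemma~\ref{lem:absorb} extends the construction of a binary injective polymorphism by \citet{equality}. The algorithm runs on finite samples, a technique of \citet{sampling}. Singleton tests on samples were used for temporal CSPs by \citet{Mottet} and \citet{singleton}, and in nested form by \citet{BG}.

The plan of the paper is this. Section~\ref{sec:prelim} fixes notation and states the results that we import. Section~\ref{sec:cores} studies infinite cores, and Section~\ref{sec:transfer} proves the transfer lemma. The algorithm and the dichotomy follow in Section~\ref{sec:dichotomy}.

\section{Preliminaries}
\label{sec:prelim}

For a structure $\bA$ with a finite relational signature, $\Csp(\bA)$ is the following problem.

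\medskip
\noindent\emph{Instance:} Finitely many variables, and constraints $R(x_1,\ldots,x_j)$ on them, with $R$ a relation of $\bA$.

\noindent\emph{Question:} Can the variables be given values in $\bA$ so that all constraints hold?
\medskip

Our structures are countable, and finite structures count as $\omega$-categorical. An $m$-ary \emph{polymorphism} of $\bA$ is a homomorphism $f\colon\bA^m\to\bA$. It \emph{fixes} a set $K$ if $f(c,\ldots,c)=c$ for all $c\in K$. By a \emph{core} we mean an $\omega$-categorical model-complete core: every endomorphism agrees on each finite set with some automorphism.

We use the following standard facts about an $\omega$-categorical structure $\bA$; see \citet{Book}. A nonempty relation is pp-definable in $\bA$ if and only if all polymorphisms preserve it. A countable structure maps homomorphically to $\bA$ if all its finite substructures do (\emph{compactness}). Finally, $\bA$ is homomorphically equivalent to a unique core, and in a core all orbits of tuples are pp-definable.

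Call $\bA$ \emph{hard} if there are a finite set $K$ and a map $\xi$, assigning an index in $\{1,\ldots,m\}$ to each $m$-ary polymorphism, such that $\xi(f)$ depends only on the restriction of $f$ to $K^m$, and
\[
f'(x_1,\ldots,x_{m'})=f(x_{\kappa(1)},\ldots,x_{\kappa(m)})\quad\text{implies}\quad \xi(f')=\kappa(\xi(f)).
\]
By \citet{wonderland}, an $\omega$-categorical structure is hard if and only if it pp-constructs $K_3$. In that case its CSP is NP-hard. Hardness is invariant under homomorphic equivalence, and a core that is not hard stays so when finitely many constants are added. The main theorem of \citet{BP} therefore gives the following.

\begin{lemma}
\label{lem:siggers}
If a core is not hard and $K$ is a finite subset, then there are polymorphisms $f,e_1,e_2$ that fix $K$ and satisfy $e_1f(x,y,x,z,y,z)=e_2f(y,x,z,x,z,y)$ for all $x,y,z$.
\end{lemma}

An idempotent operation that satisfies this identity without $e_1,e_2$ is a \emph{Siggers operation}. A finite structure with a Siggers polymorphism has its CSP in P \citep{Bulatov,Zhuk}.

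\subsection{Diagrams}

A \emph{network} is a finite directed multigraph with a distinguished loop at each node. A \emph{diagram} $D$ over it has a set $D_u$ for each node $u$ and a map $D_e\colon D_u\to D_w$ for each arrow $e$ from $u$ to $w$. Distinguished loops carry identity maps. A \emph{solution} of $D$ is a choice of $s_u\in D_u$ with $D_e(s_u)=s_w$ for all arrows. Subdiagrams, products and homomorphisms are defined node by node. For $U\subseteq D_v$, let $D\langle v,U\rangle$ be the subdiagram of those elements whose images at $v$, along all directed paths, lie in $U$.

A diagram with nonempty sets is a many-sorted structure, and all of the above applies to it. Indeed, it has the same homomorphisms and polymorphisms as the structure on $\prod_u D_u$ with a relation $\{(x,y)\mid D_e(x_u)=y_w\}$ for each arrow. The core of a diagram is again a diagram, because cores inherit all sentences $\forall\bar x\,(\phi\Rightarrow\psi)$ with $\phi,\psi$ primitive positive. In a core diagram $C$, orbits are pp-definable and finitely generated subdiagrams are finite. Hence:
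\begin{quote}
$(\dagger)$\quad Every finite set $K$ lies in a finite subdiagram $Y\subseteq C$ such that each homomorphism $Y\to C$ agrees on $K$ with an automorphism.
\end{quote}

Throughout, $G=\Aut(\Q;<)$. A diagram $D$ is \emph{rational} if each $D_u$ is a $G$-invariant subset of a finite disjoint union of powers of $\Q$, and the maps commute with $G$. Such a diagram is $\omega$-categorical. The $G$-orbits in $D_u$ are called \emph{shapes}, and they form a finite diagram $[D]$. An element is determined by its shape and the increasing list of its distinct entries. On each shape, a map $D_e$ retains a fixed subsequence of this list.

\begin{lemma}[\citealp{canonical}]
\label{lem:canon}
Let $X$ be rational, let $f\colon X^m\to D$ be a homomorphism, and let $\Delta$ be a group of automorphisms of $D$ with finitely many orbits on tuples of each length. Then there is a homomorphism $f'\colon X^m\to D$ such that
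\begin{enumerate}
\item on each finite set, $f'$ agrees with $\delta f(\gamma_1x_1,\ldots,\gamma_mx_m)$ for some $\delta\in\Delta$ and $\gamma_i\in G$;
\item the $\Delta$-orbit of a tuple $f'(\bar x_1,\ldots,\bar x_m)$ depends only on the $G$-orbits of the tuples $\bar x_i$.
\end{enumerate}
\end{lemma}

We say that $f'$ arises by \emph{canonising} $f$. A polymorphism of a rational diagram is \emph{regular} if the shape of its value depends only on the shapes of its arguments. We then let it act on shapes. Canonising with $\Delta=G$ produces a regular polymorphism.

\subsection{Stability}

A structure is \emph{$\omega$-stable} if its theory has only countably many types over each countable set. This property passes to structures interpretable with parameters, and from an $\omega$-categorical structure to its core \citep{BBM}.

We use independence, in the sense of forking, as in \citet{Pillay}. Algebraic closure is taken in $C^{\eq}$, the expansion of $C$ by its definable quotients. A \emph{strong type} over $M$ is a type over $\acl(M)$; we take $M=\emptyset$ unless stated otherwise. We identify a strong type with its set of realisations. Strong types are \emph{stationary}, meaning that they have a unique independent extension to each larger set. If $C$ is $\omega$-categorical and $\omega$-stable, then over a finite set each sort has only finitely many strong types.

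\begin{lemma}[\citealp{CHL}; see also \citealp{Pillay}]
\label{lem:CHL}
Let $C$ be $\omega$-categorical and $\omega$-stable.
\begin{enumerate}
\item Morley rank is finite and subadditive.
\item Any tuples $b,c$ are independent over $\acl(b)\cap\acl(c)$.
\item If $a\notin\acl(\emptyset)$, then $\acl(a)$ contains an element of rank one.
\item The geometry of a strongly minimal set is degenerate, or is affine or projective over a finite field.
\end{enumerate}
\end{lemma}

A rational diagram is \emph{tame} if its sets are nonempty and it is homomorphically equivalent to an $\omega$-categorical $\omega$-stable diagram that is not hard. Its core is then $\omega$-stable and not hard.

\section{Infinite cores and absorption}
\label{sec:cores}

In this section $C$ is the core of a tame diagram $D$, with homomorphisms $\pi\colon D\to C$ and $\iota\colon C\to D$.

An example shows what we are looking for. The constraint $x\neq x$ over $\N$ gives a core diagram with two nodes. One carries $\N$, the other carries the pairs of distinct numbers, and the two projections are arrows between them. Any injection $g\colon\N^2\to\N$ is a polymorphism. For a fixed pair $b$, the map $y\mapsto g(b,y)$ makes all first coordinates differ from all second coordinates, which no automorphism does. We show that every infinite core contains such a configuration.

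\begin{lemma}
\label{lem:strong}
Let $\theta$ be a $\emptyset$-definable map from an orbit of tuples of $C$ to $C^{\eq}$. On this orbit, write $x\approx y$ if $\theta x=\theta y$ and $x,y$ have the same strong type over $\theta x$. Then $\approx$ is pp-definable. In particular, a polymorphism that fixes a tuple preserves its strong type.
\end{lemma}
\begin{proof}
By stationarity, the pairs $x\approx z$ that are independent over $\theta x$ form one orbit $J$. Now $x\approx y$ is defined by $\exists z\,(J(x,z)\wedge J(y,z))$. For the last statement take $\theta$ constant.
\end{proof}

\begin{lemma}
\label{lem:atoms}
If $C$ is infinite, then there are an infinite strong type $P$ in $C^{\eq}$, whose elements form an independent set, and an element $b$ of $C$ with $|\acl(b)\cap P|\geq 2$.
\end{lemma}
\begin{proof}
Take a non-algebraic element $a$ of $C$ and an element $t\in\acl(a)$ of rank one. Interalgebraicity is a definable equivalence relation with finite classes on the orbit of $t$. Replace $t$ by its class, and let $P$ be the strong type of $t$. Then $P$ is strongly minimal and $\acl$ is a geometry on it. We call the elements of $\acl(x)\cap P$ the \emph{atoms} of $x$.

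First we show that this geometry is degenerate, so that $P$ is an independent set. If $\gamma\iota\bar c=\iota\bar c'$ with $\gamma\in G$, then applying $\pi$ shows that $\bar c$ and $\bar c'$ lie in the same orbit of $C$. So $C$, and with it each sort of $C^{\eq}$, has $2^{O(j\log j)}$ orbits of $j$-tuples. Suppose the geometry were affine or projective, and take $j$ independent points. Each subset of odd size is then the least subset whose closure contains some suitable point. Appending $j$ such points gives at least $2^{j(j-1)}$ orbits of $2j$-tuples, which is too many.

Next, every atom of a tuple is an atom of one of its entries. Otherwise there are tuples $b,c$ such that $bc$ has an atom outside $\acl(b)\cup\acl(c)$. They are independent over $M=\acl(b)\cap\acl(c)$. In an elementary extension, take copies $b_1,\ldots,b_j$ of $b$ and $c_1,\ldots,c_j$ of $c$ over $M$, all independent over $M$. By stationarity, each $b_kc_l$ has an atom $t_{kl}\notin\acl(b_k)\cup\acl(c_l)$. Two different pairs $b_kc_l$ and $b_{k'}c_{l'}$ are independent over $M$, over $\acl(b_k)$ or over $\acl(c_l)$. So the $t_{kl}$ are distinct, and hence independent. A tuple of rank $j^2$ is thus algebraic over one of rank $O(j)$, which is impossible for large $j$.

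Now suppose that no element of $C$ has two atoms. Let $a'$ be independent of $a$ with the same strong type, and let $t'\neq t$ be its atom. Take $Y$ from $(\dagger)$ for $\{a,a'\}$, and let $Y_0$ consist of the elements of $Y$ without atoms. By the previous paragraph, $t,t'\notin\acl(Y_0)$. By strong minimality, some automorphism $\alpha$ fixes $Y_0$ and sends $t'$ to $t$. For $x\in Y$, put $\psi(x)=\alpha(x)$ if $t'$ is the atom of $x$, and $\psi(x)=x$ otherwise. The image of $x$ along an arrow has the same atom as $x$ or none, so $\psi$ is a homomorphism. But $t$ is algebraic over both $\psi(a)$ and $\psi(a')$, whereas $a$ and $a'$ are independent. This contradicts $(\dagger)$.
\end{proof}

\begin{lemma}
\label{lem:absorb}
If $C$ is infinite, then there are a node $v$ and unions of strong types $R\subsetneq S\subseteq C_v^2$ such that
\begin{enumerate}
\item $(b,b)\in R$ for some $b\in C_v$;
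\item for some finite set $K$, all polymorphisms that fix $K$ preserve $R$;
\item some binary polymorphism $g$ satisfies $g(R,S)\cup g(S,R)\subseteq R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $P$ and $b\in C_v$ from Lemma~\ref{lem:atoms}, with distinct atoms $t_1,t_2$ of $b$. Polymorphisms need not act on $P$, so we pass to a finite cover of it. Choose a strong type $O$ of tuples of $C$ and a $\emptyset$-definable map $\theta$ with $\theta(O)=P$. Let $Q=O/{\approx}$, with $\approx$ as in Lemma~\ref{lem:strong}. The induced map $\theta\colon Q\to P$ has finite fibres, all of the same size. Write $x\sim y$ if $\theta x=\theta y$. Elements of $Q$ in different fibres are independent, so by stationarity:
\begin{quote}
$(*)$\quad For each $j$, the tuples in $Q^j$ with entries in $j$ different fibres form one strong type.
\end{quote}

For $i=1,2$, choose $o_i\in O$ with $\theta o_i=t_i$. Let $C'$ be the expansion of $C$ by $O$, by the strong type of independent pairs from $O$, and by the strong types of $(b,o_1)$ and $(b,o_2)$. By Lemma~\ref{lem:strong} there is a finite $K$ such that all polymorphisms of $C$ fixing $K$ are polymorphisms of $C'$. The polymorphisms of $C'$ act on $Q$. Call a relation on $Q$ \emph{invariant} if they preserve it. Invariant relations are unions of strong types, and $\not\sim$ is invariant by $(*)$.

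\medskip\noindent
\emph{Claim. Let $U\subseteq Q^4$ be invariant. If it contains tuples $s,s'$ with $s_1\not\sim s_2$ and $s'_3\not\sim s'_4$, then it contains a tuple with both properties.}
\smallskip

We may assume $s_3\sim s_4$ and $s'_1\sim s'_2$. After possibly exchanging the first two coordinates, and the last two, we also have $s_1\not\sim s_3$ and $s'_1\not\sim s'_3$. Take $f,e_1,e_2$ from Lemma~\ref{lem:siggers} for $K$.

Label the elements of each fibre by a fixed finite set $\Lambda$. By Ramsey's theorem there is an infinite sequence of fibres, whose union we identify with $\N\times\Lambda$, with the following property. For $\bar p,\bar p'\in(\N\times\Lambda)^6$, whether $f(\bar p)\sim f(\bar p')$ depends only on the labels and on the order type of the twelve indices. The same rule defines a $G$-invariant equivalence relation on $(\Q\times\Lambda)^6$.

A subgroup of $G$ that contains the pointwise stabilisers of two finite sets contains that of their intersection \citep{nominal}. So each equivalence class has a \emph{support}: a least finite set whose pointwise stabiliser preserves the class. Every member of the class contains all indices of the support. The support is nonempty, because $f$ preserves $\not\sim$.

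Take $x,y,z\in\N\times\Lambda$ with distinct indices, and put $\bar p=(x,y,x,z,y,z)$ and $\bar q=(y,x,z,x,z,y)$. The endomorphisms $e_1,e_2$ of the core preserve both $\sim$ and $\not\sim$. By the identity of Lemma~\ref{lem:siggers}, the classes of $\bar p$ and $\bar q$ therefore have the same stabiliser in $G$, and so the same support. Pick an index $i$ in it, and let $I$ and $I'$ be the sets of positions at which $i$ occurs in $\bar p$ and in $\bar q$. These sets are disjoint. Now translate $\bar q$ so that its indices differ from all those of $\bar p$, and let $i'$ be the translate of $i$.

For each position $j$, use $(*)$ to choose $(p_j,p'_j,q_j,q'_j)\in U$ with the strong type of $s$ if $j\in I$, and with that of $s'$ otherwise. If this tuple needs a fibre besides those of $p_j$ and $q_j$, we take one from our sequence that occurs in neither $\bar p$ nor $\bar q$.

The index $i$ does not occur in $\bar p'$, since $p'_j\not\sim p_j$ for $j\in I$ and $p'_j\sim p_j$ for $j\notin I$. Nor does $i'$ occur in $\bar q'$. Indeed, for $j\in I$ we have $q'_j\sim q_j$ and $j\notin I'$, while for $j\notin I$ the element $q'_j$ lies in the fibre of $p_j$ or in a new fibre. Thus $f(\bar p)\not\sim f(\bar p')$ and $f(\bar q)\not\sim f(\bar q')$. Applying $f$ to the six tuples proves the claim.
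\medskip

Since $\not\sim$ is invariant, the claim extends by induction: if each of finitely many conditions $x_i\not\sim x_j$ is met by some tuple of an invariant relation, then one tuple meets them all. Apply this to the relation formed by the restrictions of all binary polymorphisms of $C'$ to a finite subset of $Q^2$. Single conditions are met by the two projections. By compactness, we obtain a polymorphism $g$ of $C'$ such that
\begin{equation}
\label{eq:inj}
g(x,y)\sim g(x',y')\quad\text{implies}\quad x\sim x'\text{ and }y\sim y'.
\end{equation}

Let $B$ be the strong type of $b$. For $z\in B$, let $L_i(z)$ be the set of all $\theta o$ such that $(z,o)$ has the strong type of $(b,o_i)$. This is a nonempty finite set whose size does not depend on $z$. By \eqref{eq:inj} we have $|L_i(g(z,z))|\geq|L_i(z)|^2$, so the size is one. Thus $L_1,L_2$ are maps from $B$ onto $P$. Put
\[
S=B^2,\qquad R=\{(z,z')\in S\mid L_1(z)\neq L_2(z')\}.
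\]
Then $(b,b)\in R\neq S$. The relation $R$ is pp-definable in $C'$, so it is a union of strong types and satisfies the second condition. The third follows from \eqref{eq:inj}.
\end{proof}

\section{Classification Transfer}
\label{sec:transfer}

\subsection{Good diagrams}

Fix $n\geq1$. Let $\mathcal V$ be the variety generated by all algebras that have at most $n$ elements and whose only basic operation is a Siggers operation. For a finite set $A$, the free algebra $\F(A)$ of $\mathcal V$ is finite. Applying $\F$ to the sets and maps of a finite diagram gives another finite diagram.

A rational diagram $X$ is \emph{$0$-good} if
\begin{itemize}
\item it has a finite subdiagram with nonempty sets and surjective maps, and
\item the diagram $\F([X])$ has a solution.
\end{itemize}
It is \emph{$(k+1)$-good} if it is $0$-good and, for each node $v$ and each $a\in X_v$, some $k$-good diagram has a homomorphism to $X$ with constant value $a$ at $v$.

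Let $X\otimes X'$ be the subdiagram of $X\times X'$ formed by the pairs $(x,x')$ in which all entries of $x$ are smaller than all entries of $x'$. Its diagram of shapes is $[X]\times[X']$. If $p$ is a homomorphism of networks that preserves distinguished loops, then the \emph{pullback} $p^*X$ has sets $X_{p(u)}$ and maps $X_{p(e)}$.

\begin{lemma}
\label{lem:good}
If $X$ and $X'$ are $k$-good, then so are $X\otimes X'$ and $p^*X$.
\end{lemma}
\begin{proof}
For $p^*X$, pull back all witnesses. For $X\otimes X'$, the finite subdiagram is the product of the two given ones, after the second has been translated far enough to the right. Let $(t_u)$ and $(t'_u)$ be solutions of $\F([X])$ and $\F([X'])$, regarded as terms whose variables are shapes. In $t_u$, replace each variable $\sigma$ by the copy of $t'_u$ in which each variable $\sigma'$ is renamed $(\sigma,\sigma')$. This construction commutes with substitution of variables, so it gives a solution of $\F([X]\times[X'])$.

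For the inductive step, let $(a,a')\in(X\otimes X')_v$, and take witnesses $Z\to X$ and $Z'\to X'$ for $a$ and $a'$. Choose $c\in\Q$ above the entries of $a$ and below those of $a'$. Compose the witnesses with order embeddings of $\Q$ into $(-\infty,c)$ and $(c,\infty)$ that fix $a$ and $a'$, respectively. Together they map $Z\otimes Z'$ to $X\otimes X'$ as required.
\end{proof}

\subsection{From good diagrams to solutions}

The next lemma carries the whole transfer. The set $N$ serves only the induction, and will be empty in the application.

\begin{lemma}
\label{lem:transfer}
Let $1\leq r\leq n$, let $D$ be tame, and let $N$ be a set of nodes such that $D_u$ has at most $r$ shapes for every $u\notin N$. Suppose that some $2r$-good diagram has a homomorphism to $D$ that is constant at each node of $N$. Then $D$ has a solution.
\end{lemma}
\begin{proof}
We use induction on $r$, for all networks at once. A \emph{$k$-source} is a homomorphism from a $k$-good diagram that is constant at each node of $N$. By Lemma~\ref{lem:good}, a polymorphism applied to $k$-sources gives a $k$-source, defined on the $\otimes$-product of their domains.

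Let $r=1$. The source maps a finite subdiagram with nonempty sets and surjective maps onto another such subdiagram $Z\subseteq D$. Each $Z_u$ lies in a single shape. Let $s_u$ be the element of this shape whose $i$th smallest entry is the maximum of the $i$th smallest entries of the elements of $Z_u$. The maps of $Z$ are surjective and retain fixed subsequences of entries, so $(s_u)$ is a solution.

Let $r>1$. A \emph{stock} of a rational subdiagram $E\subseteq D$ is a family of nonempty sets $\Sigma_u\subseteq[E]_u$ in which every $\sigma\in\Sigma_u$ has a \emph{witness}. This is a $(2r-1)$-source into $E$ whose values have shape $\sigma$ at $u$, and have shapes in $\Sigma_w$ at every node $w$. The shapes met by the given $2r$-source form a stock of $D$.

There are finitely many rational subdiagrams of $D$. Let $E$ be minimal among those that are tame and have a stock. A union of stocks is a stock, so $E$ has a largest stock $\Sigma$. The image of a stock under a regular polymorphism is a stock, so $\Sigma$ is closed under regular polymorphisms. Let $C$ be the core of $E$, with homomorphisms $\pi\colon E\to C$ and $\iota\colon C\to E$. We first draw four consequences from minimality.

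\medskip\noindent
\emph{Claim 1. Every $a\in E_v$ is the value of a polymorphism of $E$ at arguments with shapes in $\Sigma_v$. Consequently, some $(2r-2)$-source into $E$ has constant value $a$ at $v$.}
\smallskip

The set $U$ of these values is preserved by all polymorphisms, so it has a pp-definition. Let $U^C$ be defined in $C$ by the same formula. The rational diagram $E\langle v,U\rangle$ contains the images of all witnesses, so it has a stock. It is homomorphically equivalent to $C\langle v,U^C\rangle$. The latter is definable in $C$, and it is not hard because the polymorphisms of $C$ restrict to it. So $E\langle v,U\rangle$ is tame, and $U=E_v$ by minimality.

The domain of a witness is $(2r-1)$-good. Hence each element with a shape in $\Sigma_v$ is, after composition with a member of $G$, the constant value at $v$ of a $(2r-2)$-source. Applying the polymorphism to these sources gives the second statement.

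\medskip\noindent
\emph{Claim 2. The image of every endomorphism of $E$ meets every shape.}
\smallskip

Otherwise canonising gives a regular endomorphism that misses a shape. The shapes that it meets form a proper rational subdiagram. This is homomorphically equivalent to $E$ and has the image of $\Sigma$ as a stock, contrary to minimality.

\medskip\noindent
\emph{Claim 3. Let $g$ be a regular binary polymorphism of $E$, and let $E_v$ have at least two shapes. Then $E_v$ has no shape $\varepsilon$ such that $g(\sigma,\sigma')=\varepsilon$ implies $\sigma=\sigma'=\varepsilon$.}
\smallskip

Suppose it has, and let $U=E_v\setminus\varepsilon$. We show that $E\langle v,U\rangle$ has a stock and is tame, which contradicts minimality.

\emph{Polymorphisms preserve $\varepsilon$.} Suppose that an endomorphism sends an element of $\varepsilon$ into $U$. As $\varepsilon$ is a $G$-orbit, each $x\in E_v$ is then sent into $U$ by some endomorphism $\alpha_x$. The endomorphism $g(\cdots g(\alpha_{x_1},\alpha_{x_2})\cdots,\alpha_{x_j})$ sends all of $x_1,\ldots,x_j$ into $U$. By compactness some endomorphism misses $\varepsilon$, contrary to Claim~2. So endomorphisms preserve $\varepsilon$. The same follows for a polymorphism $f$, by considering the endomorphisms $x\mapsto f(\gamma_1x,\ldots,\gamma_mx)$ with $\gamma_i\in G$. By Claim~1, therefore, $\Sigma_v\neq\{\varepsilon\}$.

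\emph{A stock.} For a nonempty word $w=\sigma_1\cdots\sigma_j$ over $\Sigma_u$, let $\hat w\colon\Sigma_u\to\Sigma_u$ apply $g(\cdot,\sigma_1),\ldots,g(\cdot,\sigma_j)$ in this order. Call $w$ \emph{saturated} if the image of $\hat w$ has the least possible size and, in case $u=v$, some letter differs from $\varepsilon$. Saturated words exist, and a word with a saturated factor is saturated. Let $\Sigma'_u$ be the union of the images of the maps $\hat w$ with $w$ saturated. Then $\varepsilon\notin\Sigma'_v$, so it suffices to show that $\Sigma'$ is a stock.

Choose a saturated word at each node and a witness for each of its letters. Concatenate these witnesses into one list $\phi_1,\ldots,\phi_l$. At every node, the shapes of any values of $\phi_1,\ldots,\phi_l$ then spell a saturated word. Now let $\sigma$ lie in the image of $\hat w$, where $w$ is saturated at $u$. Let $\phi_0$ be a witness for $\sigma$, and let $\phi_{l+1},\ldots,\phi_m$ be witnesses for the letters of $w$. Let $L$ be the factorial of the largest number of shapes at a node of $E$. Define a $(2r-1)$-source $\psi(x_0,\ldots,x_m)$ by starting from $\phi_0(x_0)$ and applying the sequence of maps
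\[
g(\cdot,\phi_1(x_1)),\ \ldots,\ g(\cdot,\phi_m(x_m))
\]
$L$ times over. All values of $\psi$ have shapes in $\Sigma'$. At $u$, one pass through the sequence acts on shapes by a word ending in $w$. So it maps the image of $\hat w$ into itself, and it permutes this image since no word has a smaller one. Hence $L$ passes fix $\sigma$, and $\psi$ is the required witness.

\emph{Stability.} Endomorphisms also preserve $U$. Indeed, let $x\in U$ and suppose that an endomorphism $\alpha$ has $\alpha x\in\varepsilon$. By Claim~2 for $\iota\pi$, we may assume that $x=\iota c$. Some automorphism $\delta$ of $C$ sends $\pi\alpha\iota c$ to $c$. Then $\iota\delta\pi$ sends $\alpha x\in\varepsilon$ to $x\in U$, which is impossible.

Put $U^C=\iota^{-1}(U)$. It follows that $\pi(U)\subseteq U^C$. Moreover, if $c\in U^C$ and $c'$ lies in the orbit of $c$, then $c'=\delta\pi\iota c$ for an automorphism $\delta$, and so $\iota c'=\iota\delta\pi(\iota c)\in U$. Thus $U^C$ is definable in $C$. Hence $E\langle v,U\rangle$ is homomorphically equivalent to the $\omega$-categorical $\omega$-stable diagram $B=C\langle v,U^C\rangle$.

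\emph{$B$ is not hard.} The polymorphism $g^C(x,y)=\pi g(\iota x,\iota y)$ of $C$ takes its value in $B$ whenever one argument lies in $B$. Suppose that $\xi$ and $K$ witness the hardness of $B$. After possibly exchanging the arguments of $g^C$, we have $\xi(g^C|_B)=1$. For an $m$-ary polymorphism $f$ of $C$ that fixes $K$, let $f^+$ be the restriction to $B$ of $g^C(f(x_1,\ldots,x_m),y)$. Identifying $x_1,\ldots,x_m$ gives an operation that agrees with $g^C$ on $K$, so $\xi(f^+)\leq m$. Then $f\mapsto\xi(f^+)$ shows that $C$ with constants for $K$ is hard, which it is not. This proves Claim~3.

\medskip\noindent
\emph{Claim 4. Let $g$ be a regular binary polymorphism of $E$. With $L$ as above, let $g_1(x,y)$ be the result of applying $g(\cdot,y)$ to $x$ exactly $L$ times, and put
\[
h(x,y)=g_1(y,g_1(x,y)).
\]
If $E_u$ has at least two shapes, then for each shape $\varepsilon$ of $E_u$ the map $h(\cdot,\varepsilon)$ on $[E]_u$ is not surjective.}
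\smallskip

By the choice of $L$, each map $g_1(\cdot,\sigma)$ on shapes is idempotent. Suppose $h(\cdot,\varepsilon)$ is surjective. Then $g_1(\cdot,\varepsilon)$ and $g_1(\varepsilon,\cdot)$ are bijections, and the first is the identity. Let $g_1(\sigma,\sigma')=\varepsilon$. By idempotence, $g_1(\varepsilon,\sigma')=\varepsilon=g_1(\varepsilon,\varepsilon)$. So $\sigma'=\varepsilon$, and then $\sigma=\varepsilon$. This contradicts Claim~3 for $g_1$.

\medskip\noindent
\emph{Case A. The core $C$ is finite.} Canonise $\pi$ with $\Delta$ trivial, so that it is constant on shapes. It is surjective, because $\pi\iota$ is an automorphism. Hence $|C_u|\leq n$ for $u\notin N$. By Lemma~\ref{lem:siggers} with $K=C$, the diagram $C$ has a Siggers polymorphism. This makes each $C_u$ an algebra and each $C_e$ a homomorphism.

Compose a source $X\to E$ with $\pi$ and canonise. We get a homomorphism $\chi\colon[X]\to C$ that is constant at each node of $N$. The subalgebra generated by the image of $\chi_u$ has one element if $u\in N$, and at most $n$ otherwise, so it belongs to $\mathcal V$. Therefore $\chi$ extends to a homomorphism $\F([X])\to C$. Since $\F([X])$ has a solution, so do $C$, $E$ and $D$.

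\medskip\noindent
\emph{Case B. The core $C$ is infinite.} We derive a contradiction. Take $v,R,S,b,K,g$ from Lemma~\ref{lem:absorb}.

We first move these data to $E$. Canonise $\pi$, with $\Delta$ the group of automorphisms that preserve each of the finitely many strong types in $C_v^2$. The preimages of these strong types are now $G$-invariant. Compose $\pi$ with an automorphism so that $\pi\iota$ fixes a representative of each of them. The preimages are still $G$-invariant, and by Lemma~\ref{lem:strong} the map $\pi\iota$ preserves each strong type in $C_v^2$. Put $R^E=\pi^{-1}(R)$ and $S^E=\pi^{-1}(S)$, so that $\iota(R)\subseteq R^E$ and $\iota(S)\subseteq S^E$.

Canonising $\iota g(\pi x,\pi y)$ gives a regular polymorphism of $E$ that maps both $R^E\times S^E$ and $S^E\times R^E$ into $R^E$. Let $h$ be formed from it as in Claim~4. Then
\begin{equation}
\label{eq:h}
h(R^E,S^E)\subseteq R^E.
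\end{equation}

Let $W\subseteq S$ contain one pair from each strong type in $S$, and take $Y\subseteq C$ from $(\dagger)$ for the entries of these pairs. We build a new network. It has a node $(u,y)$ for each $y\in Y_u$, and an arrow from $(u,y)$ to $(w,C_e(y))$ for each old arrow $e$ from $u$ to $w$. For each $(y,y')\in W$ it has an \emph{extra} node, with a distinguished loop and with arrows to $(v,y)$ and $(v,y')$. Let $N'$ consist of the extra nodes and the nodes $(u,y)$ with $u\in N$.

Over this network, let $E'$ carry $E_u$ at $(u,y)$, with the old maps, and $R^E$ at each extra node, with the two projections. Define $C'$ from $C$ and $R$ in the same way. Through $\pi$ and $\iota$, the diagrams $E'$ and $C'$ are homomorphically equivalent. The diagram $C'$ is definable in $C$ over $K$, and the polymorphisms of $C$ that fix $K$ act on it, so it is $\omega$-stable and not hard. Thus $E'$ is tame.

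By Claim~1, some $(2r-2)$-source $X\to E$ has constant value $\iota b$ at $v$. Let $p$ send $(u,y)$ to $u$, the extra nodes to $v$, and the arrows leaving extra nodes to the distinguished loop at $v$. Since $(\iota b,\iota b)\in R^E$, we obtain a homomorphism $p^*X\to E'$ that is constant at each node of $N'$. Its domain is $2(r-1)$-good by Lemma~\ref{lem:good}.

Define $\rho(x)=h(x,\iota y)$ at the node $(u,y)$, and $\rho(x,x')=(h(x,\iota y),h(x',\iota y'))$ at the extra node for $(y,y')$. By \eqref{eq:h}, this is an endomorphism of $E'$. The shapes that meet its image form a rational diagram $E''$. It is homomorphically equivalent to $E'$, and hence tame. By Claim~4, it has at most $r-1$ shapes at each node outside $N'$. The inductive hypothesis applies to $p^*X\to E'\to E''$, and shows that $E''$ has a solution. So $C'$ has one too.

A solution of $C'$ is a homomorphism $Y\to C$ that maps $W$ into $R$. By $(\dagger)$, some automorphism of $C$ maps $W$ into $R$. But automorphisms permute the strong types, and $R$ contains fewer of them than $S$ does. This contradiction completes the proof.
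\end{proof}

\section{Tractability and the dichotomy}
\label{sec:dichotomy}

\subsection{The algorithm}

It remains to find a good diagram efficiently. Let $D$ be rational, let $Z\subseteq D$ be a finite subdiagram, and let $T\subseteq\Q$ be finite, with pointwise stabiliser $G_T$. We define a rational diagram $Z^T$ in which the entries from $T$ have become part of the shape. Its elements at $u$ are the tuples $(\omega,q_1,\ldots,q_j)$ with $q_1<\cdots<q_j$, where $\omega$ is a $G_T$-orbit that meets $Z_u$ and whose members have $j$ distinct entries outside $T$. An arrow sends $\omega$ to its image in $D$, and retains the $q_i$ that correspond to retained entries.

The diagrams $Z^T$ and $G_TZ$ are homomorphically equivalent. In one direction, send an element of $G_TZ$ to its orbit and its list of entries outside $T$. For the other, fix an order embedding $\beta_J\colon\Q\to J$ for each open interval $J$ into which $T$ divides $\Q$. Send $(\omega,q_1,\ldots,q_j)$ to the member of $\omega$ whose $i$th entry outside $T$ is $\beta_J(q_i)$, where $J$ is the interval that $\omega$ prescribes for this entry.

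The procedure $\Test(k,Z,T)$ takes finite sets $Z_u\subseteq D_u$ and works on its own copy of them.

\begin{enumerate}
\item As long as possible, delete an element $a$ from a set $Z_v$ for one of these reasons:
\begin{enumerate}
\item the image of $a$ along some arrow is not in $Z$;
\item along some arrow into $v$, the element $a$ has no preimage in $Z$;
\item $k>0$ and $\Test(k-1,Z',T')$ rejects, where $Z'$ is $Z$ with $Z_v$ replaced by $\{a\}$, and $T'$ is $T$ together with the entries of $a$.
\end{enumerate}
\item Accept if all sets $Z_u$ are nonempty and $\F([Z^T])$ has a solution. Otherwise reject.
\end{enumerate}

\begin{lemma}
\label{lem:test}
If $Z$ contains a solution of $D$, then $\Test(k,Z,T)$ accepts. If the procedure accepts, then $Z^T$ is $k$-good for the final value of $Z$.
\end{lemma}
\begin{proof}
Both statements go by induction on $k$. No element of a solution is ever deleted, and the $G_T$-orbits of these elements form a solution of $\F([Z^T])$. This proves the first.

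Suppose the procedure accepts. The final $Z$ is a subdiagram with nonempty sets and surjective maps, and it embeds into $Z^T$. So $Z^T$ is $0$-good. Let $k>0$ and $a\in Z_v$. The recursive call for $a$ accepts, with a final subdiagram $Z'\subseteq Z$ such that $(Z')^{T'}$ is $(k-1)$-good. The composite
\[
(Z')^{T'}\to G_{T'}Z'\subseteq G_TZ\to Z^T
\]
is constant at $v$, and the shape of its value corresponds to $G_Ta$. Composing with members of $G$ reaches every element of this shape, and every shape at $v$ arises from some $a$.
\end{proof}

\subsection{The classification}

\begin{theorem}
\label{thm:main}
Let $\bA$ have a finite relational signature and a first-order interpretation in $(\Q;<)$. Suppose that $\bA$, or merely its core, is $\omega$-stable. If $\bA$ pp-constructs $K_3$, then $\Csp(\bA)$ is NP-complete. Otherwise $\Csp(\bA)$ is in P.
\end{theorem}
\begin{proof}
Let the interpretation have dimension $d$. The preimages of the domain and the relations of $\bA$ form a structure $\bB$ on a subset of $\Q^d$. It is $G$-invariant and homomorphically equivalent to $\bA$. If an instance with $m$ variables has a solution in $\bB$, then it has one with all entries in $\{1,\ldots,dm\}$. So the problem is in NP, and it is NP-complete if $\bA$ is hard.

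Suppose that $\bA$ is not hard. Let $n$ bound the number of $G$-orbits in the domain and in each relation of $\bB$. We reject any instance that uses an empty relation. Any other instance gives a rational diagram $D$ as follows. Each variable is a node that carries the domain of $\bB$. Each constraint is a node that carries its relation, with the coordinate projections as arrows to its variables. The solutions of $D$ are those of the instance.

The same construction over the core of $\bA$ gives a homomorphically equivalent diagram. This diagram is definable in the core, and the polymorphisms of the core act on it. Hence $D$ is tame.

Let $Z$ consist of the elements of $D$ with entries in $\{1,\ldots,dm\}$, and run $\Test(2n,Z,\emptyset)$. By Lemma~\ref{lem:test}, it accepts if the instance is satisfiable. If it accepts, then a $2n$-good diagram maps to $D$. In that case $D$ has a solution by Lemma~\ref{lem:transfer}, with $r=n$ and $N=\emptyset$.

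The recursion has depth $2n$ and $Z$ has polynomial size, so there are polynomially many calls. In every call, $|T|$ is bounded in terms of $\bA$. Hence each node of $Z^T$ has at most $M$ shapes, for a constant $M$. Let $\F_M$ be the free algebra of $\mathcal V$ on $M$ generators. Each set of $\F([Z^T])$ is then a subalgebra of $\F_M$, and the graph of each map is a subalgebra of $\F_M^2$. So Step~2 is an instance of the CSP of one fixed finite structure, namely $\F_M$ with all its invariant unary and binary relations. This structure has a Siggers polymorphism, and its CSP is in P.
\end{proof}

A structure is \emph{finitely homogeneous} if it is homogeneous in a finite relational signature.

\begin{corollary}
\label{cor:main}
Let $\bA$ have a finite relational signature, and be one of the following:
\begin{enumerate}
\item an $\omega$-stable first-order reduct of a finitely homogeneous structure;
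\item a first-order reduct of a stable finitely homogeneous structure;
\item a structure with a first-order interpretation in $(\N;=)$.
\end{enumerate}
Then $\Csp(\bA)$ is NP-complete if $\bA$ pp-constructs $K_3$, and is in P otherwise. In particular, the Bodirsky--Pinsker conjecture holds for all $\omega$-stable structures in its scope.
\end{corollary}
\begin{proof}
The structures of the first kind are interpretable in $(\Q;<)$, by \citet{Lachlan} and \citet{Macpherson}; see \citet{BBM} for this formulation. A stable finitely homogeneous structure is $\omega$-stable, so the second kind is contained in the first. Structures of the third kind are $\omega$-stable and interpretable in $(\Q;<)$, because $(\N;=)$ is. Now apply Theorem~\ref{thm:main}.
\end{proof}

\section{Final Remarks}

The proof needs no list of the languages in question or of their polymorphisms. It also never requires a core to be interpretable in $(\N;=)$. The order of $\Q$ provides regular operations and the base of the induction, even though it is invisible in a stable language. Stability is needed only to obtain Lemma~\ref{lem:absorb}.

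The classification of all structures interpretable in $(\Q;<)$ remains open. Our construction of an injective operation has no analogue there: the tractable temporal language with the relations $x<y$ and $x=\min(y,z)$ has no binary injective polymorphism. The procedure of Section~\ref{sec:dichotomy} still runs in polynomial time for every such structure, and never rejects a satisfiable instance. We do not know whether, for suitable $n$ and $k$, it solves all those that are not hard.

\end{document}
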